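\documentclass{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{problem}{Problem}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Ent}{\mathcal{E}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Law}{Law}
\title{Entire solutions for viscous conservation laws and Hamilton--Jacobi equations with convex flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
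In this paper we classify the bounded entire solutions of the viscous conservation law $u_t+H(u)_x=u_{xx}$ for every smooth flux with $H''>0$. We prove that they are in one-to-one correspondence with the compactly supported probability measures on $\R$. This was known for Burgers' equation, where it follows from the Cole--Hopf transformation, and was left open for other fluxes by Gallay and Scheel. The same classification holds for the Lipschitz entire solutions of $U_t+H(\nabla U)=\Delta U$ in any dimension. As consequences we describe all traveling waves and all mergers of viscous shocks, and we show that for generic initial data every entire solution in the admissible range belongs to the $\omega$-limit set. The proof rests on a Liouville theorem for the linearized equation, which is obtained from a stability estimate, blow-up limits and the strong maximum principle.
\end{abstract}

\tableofcontents

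\section{Introduction}
In this paper we consider the scalar viscous conservation law
\begin{equation}\label{CL}
\partial_tu+\partial_xH(u)=\partial_x^2u,\qquad x\in\R,
\end{equation}
with a convex flux $H$. A solution is called \emph{entire} if it is defined for all $t\in\R$. If $u$ is a bounded solution for $t>0$, every limit of $u(t_n+\cdot,x_n+\cdot)$ with $t_n\to\infty$ is a bounded entire solution. The entire solutions are therefore the possible local long time behaviors of \eqref{CL}. Constants and viscous shocks are examples, and our aim is to find all the others.

Writing $u=\partial_xU$, equation \eqref{CL} becomes the case $d=1$ of the viscous Hamilton--Jacobi equation
\begin{equation}\label{HJ}
\partial_tU+H(\nabla U)=\Delta U,\qquad x\in\R^d,
\end{equation}
which we study for all $d\geq1$. \emph{Throughout the paper $H:\R^d\to\R$ is strictly convex and $\nabla H$ is locally H\"older continuous.} For a compact convex set $K\subset\R^d$ we denote by $\Ent_K$ the set of classical entire solutions of \eqref{HJ} with $\nabla U\in K$ and $U(0,0)=0$, endowed with locally uniform convergence. The union of these sets is denoted by $\Ent$. For $d=1$ the map $U\mapsto\partial_xU$ identifies $\Ent_K$ with the entire solutions of \eqref{CL} with values in $K$.

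The simplest elements of $\Ent$ are the affine functions
\[\ell_z(t,x)=z\cdot x-H(z)t,\qquad z\in\R^d.\]
If $H(p)=|p|^2/2$, then $e^{-U/2}$ is a positive solution of the heat equation. The representation theorem for such solutions shows that $\Ent$ consists exactly of the functions
\begin{equation}\label{CH}
U(t,x)=-2\log\int e^{-\ell_z(t,x)/2}\,\mu(dz),
\end{equation}
where $\mu$ is a compactly supported probability measure. For other fluxes there is no such formula, so the measure has to be defined in a different way.

We use the backward stochastic characteristics of $U$. These are the solutions of
\begin{equation}\label{SDE}
dX_s=-\nabla H\big(\nabla U(-s,X_s)\big)\,ds+\sqrt2\,dB_s,\qquad X_0=0,
\end{equation}
where $B$ is a Brownian motion. The gradient $\nabla U(-s,X_s)$ is a bounded martingale, so we can define
\begin{equation}\label{defmu}
Z=\lim_{s\to\infty}\nabla U(-s,X_s),\qquad \mu_U=\Law(Z).
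\end{equation}
For the solution \eqref{CH}, the process $X$ is a mixture of Brownian motions with constant drifts $-z$, and $\mu_U=\mu$.

\subsection{Summary of previous results}
The stability of the viscous shocks of \eqref{CL} goes back to Il'in and Oleinik \cite{IO}. The $L^1$ theory is developed in \cite{FS,Serre}. These results concern data with prescribed behavior at $x=\pm\infty$.

The work closest to the present one is that of Gallay and Scheel \cite{GS}, who study arbitrary bounded data. For convex fluxes they prove that the $\omega$-limit set, taken up to translations, contains a constant or a shock. For Burgers' equation they refine the parametrization \eqref{CH}, which appears in \cite{Kar} and rests on a theorem of Widder \cite{Widder} (see \cite{LZ} for $d\geq2$). They also construct data for Burgers' equation whose $\omega$-limit set is not reduced to the translates of one shock. The description of the entire solutions for the other convex fluxes was left open in \cite{GS}.

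For \eqref{HJ} with $H(p)=|p|^m$ there are Liouville theorems, which give conditions under which a solution is constant. We refer to \cite{Lions} for stationary solutions and to \cite{SZ,CS} for ancient solutions with sublinear growth. Families of solutions indexed by measures have been constructed for the Fisher--KPP equation \cite{HN} and for forced mean curvature motion \cite{MRR}. To the best of our knowledge, no classification of $\Ent$ was known for any non-quadratic strictly convex $H$, even for $d=1$.

The blow-up argument in Theorem \ref{thm.liouville} is in the spirit of the work of Dematt\`e and Vel\'azquez \cite{DV} on a Stefan problem with radiation. In order to show that their traveling waves have a limit at infinity, they prove a Liouville theorem in three steps. First, near points where the supremum or the infimum is approached, translation limits and the maximum principle show that the solution is almost constant on long intervals. Second, a stability theorem shows that small oscillation spreads in the direction selected by the transport term. Third, the region where the solution is close to its supremum must then meet the region where it is close to its infimum, so the two values agree.

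The entire solutions of \eqref{HJ} are not constant. Our Liouville theorem therefore concerns the \emph{linearized} equation, separately for each value of $Z$, with parabolic regions along the characteristics in place of intervals.

Several other ingredients are adapted from known arguments. The representation by characteristics is standard in stochastic control \cite{FlS}, and the bound on second derivatives along them is the one of the adjoint method \cite{Evans}. For quadratic $H$, the rate in Lemma \ref{lem.rates} is the familiar decay of the covariance in stochastic localization \cite{Eldan}. The maximization in Theorem \ref{thm.exist} is a finite-dimensional form of the duality in \cite{MT}, and exponential subsolutions like those of Corollary \ref{cor.merger} are used in \cite{MRR}. The identity \eqref{sym} is of the type used by Lasry and Lions \cite{LL07} for uniqueness in mean field games.

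\subsection{Main results, plan of the paper and notation}
Let $\Reg$ be the open set of points near which $H$ is of class $C^2$ with positive definite Hessian. Let $\mathcal P(K)$ be the set of probability measures on $K$ with the weak topology.

\begin{theorem}\label{thm.main}
Let $K\subset\R^d$ be compact and convex.
\begin{enumerate}
\item[(i)] The map $U\mapsto\mu_U$ is continuous from $\Ent_K$ onto $\mathcal P(K)$.
\item[(ii)] If $U^1,U^2\in\Ent_K$ have the same measure $\mu$ and $\supp\mu\subset\Reg$, then $U^1=U^2$.
\end{enumerate}
In particular, if $H\in C^2$ and $D^2H>0$, the map $U\mapsto\mu_U$ is a homeomorphism from $\Ent_K$ onto $\mathcal P(K)$. For $d=1$ it parametrizes all entire solutions of \eqref{CL} with values in $K$.
\end{theorem}

No assumption is made on the behavior as $t\to-\infty$, and the measure may be singular. The second result shows that all these solutions are needed to describe the long time behavior. Let $\mathcal X_K$ be the compact metric space of Lipschitz functions $U_0$ with $U_0(0)=0$ and $\nabla U_0\in K$ a.e., with locally uniform convergence. If $U$ solves \eqref{HJ} with initial value $U_0$, let $\omega(U_0)$ be the set of locally uniform limits of $U(t_n+\cdot,\cdot)-U(t_n,0)$ with $t_n\to\infty$. No translations in space are allowed in this definition.

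\begin{theorem}\label{thm.omega}
Assume that $H\in C^2$, $D^2H>0$ and that $K$ has non-empty interior. Then $\omega(U_0)\subset\Ent_K$ for all $U_0\in\mathcal X_K$, and $\omega(U_0)=\Ent_K$ for all $U_0$ in a dense $G_\delta$ subset of $\mathcal X_K$.
\end{theorem}

In Section \ref{sec.exist} we show that entire solutions are concave and we prove part (i) of Theorem \ref{thm.main}. Section \ref{sec.unique} contains the stability estimate, the Liouville theorem and the proof of part (ii). In Section \ref{sec.asympt} we read off the shape of $U$ from $\mu_U$, classify traveling waves and shock mergers, and prove Theorem \ref{thm.omega}.

\medskip
We write
\[\B(z,p)=H(z)-H(p)-\nabla H(p)\cdot(z-p),\qquad \LL_U\phi=\partial_t\phi+\nabla H(\nabla U)\cdot\nabla\phi-\Delta\phi .\]
By strict convexity, $\B(z,p)>0$ for $z\ne p$ and $\nabla H$ is injective. Any two solutions $U,V$ of \eqref{HJ} satisfy
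\begin{equation}\label{diff}
\LL_U(V-U)=-\B(\nabla V,\nabla U).
\end{equation}
The $1$-Wasserstein distance is denoted by $d_1$. We use the following standard facts (see \cite{Lie} for the parabolic theory and \cite{KS} for the diffusions).
\begin{enumerate}
\item[(F1)] The difference of two solutions with gradients in $K$ solves a linear equation with bounded drift, so the comparison principle holds. The Cauchy problem for data with gradient in $K$ has a unique solution with gradient in $K$, which depends continuously on the data for locally uniform convergence.
\item[(F2)] For such solutions, Duhamel's formula gives $|U(t+s,x)-U(t,x)|\le C(s+\sqrt s)$. By interior estimates, $\partial_tU$ and $D^2U$ are then uniformly bounded and uniformly H\"older continuous away from the initial time, and up to that time if the gradient of the datum has bounded derivatives of all orders. Hence $\Ent_K$ is compact, and convergence in $\Ent_K$ implies locally uniform convergence of $\partial_tU$, $\nabla U$ and $D^2U$. Taking difference quotients, $\partial_tU$ and $\partial_{x_i}U$ are classical solutions of $\LL_U\phi=0$.
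\item[(F3)] Let $\PP_{t,x}$ be the law of the solution of \eqref{SDE} for $s\ge-t$ with $X_{-t}=x$, and let $\PP=\PP_{0,0}$. These laws are well defined and Markov, and $X_s$ has a positive density for $s>-t$. It\^o's formula reads
\begin{equation}\label{ito}
d\,\phi(-s,X_s)=-\LL_U\phi\,ds+\sqrt2\,\nabla\phi\cdot dB_s .
\end{equation}
For two bounded drifts $b^1,b^2$, the relative entropy of the law $\PP^2$ with respect to $\PP^1$ on the time interval $[0,T]$ equals $\frac14\E^2\int_0^T|b^1-b^2|^2ds$ (Girsanov's theorem).
\end{enumerate}

\section{Existence of entire solutions with a prescribed measure}\label{sec.exist}
In this section we prove part (i) of Theorem \ref{thm.main}. Constants depend only on $d$, $H$ and $K$.

\subsection{Concavity of the entire solutions}
For $d=1$ and $H''>0$, concavity in $x$ follows from Oleinik's inequality. We need it jointly in $(t,x)$, and we obtain it from translation limits.

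\begin{lemma}\label{lem.concave}
Every $U\in\Ent_K$ is concave on $\R^{1+d}$. A solution of the Cauchy problem whose datum is concave with gradient in $K$ is concave in $x$.
\end{lemma}
\begin{proof}
Let $\xi=(\tau,h)$ with $\tau\le0$, and put $D=U(\cdot+\xi)+U(\cdot-\xi)-2U$. By (F2), $U$ is globally Lipschitz, so $D$ is bounded. By \eqref{diff}, $\LL_UD\le0$.

Assume that $M=\sup D>0$ and choose $\zeta_n\in\R^{1+d}$ with $D(\zeta_n)\to M$. A subsequence of $U(\zeta_n+\cdot)-U(\zeta_n)$ converges to some $\bar U\in\Ent_K$. Its second difference $\bar D$ satisfies $\LL_{\bar U}\bar D\le0$ and $\bar D\le M=\bar D(0,0)$. The strong maximum principle gives $\bar D=M$ for $t\le0$. Thus $\bar U(n\xi)$ grows quadratically as $n\to\infty$, which is impossible for a Lipschitz function. Hence $D\le0$. Since $D$ is even in $\xi$ and $U$ is continuous, $U$ is concave.

The second claim follows from the weak maximum principle for $D$ with $\tau=0$.
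\end{proof}

\subsection{The limit of the gradient along the characteristics}
Along a characteristic we write
\[p_s=\nabla U(-s,X_s),\qquad q_s=\partial_tU(-s,X_s),\qquad \alpha_s=-\Delta U(-s,X_s)=-q_s-H(p_s).\]
We call $U$ \emph{admissible with horizon} $T$ in two cases: if $U\in\Ent_K$ and $T=\infty$, or if $T<\infty$ and $U$ solves the Cauchy problem from time $-T$ with a concave datum whose gradient lies in $K$ and has bounded derivatives of all orders. In both cases $p_s$ and $q_s$ are bounded martingales by (F2) and \eqref{ito}, and $\alpha_s\ge0$ by Lemma \ref{lem.concave}.

\begin{lemma}\label{lem.mart}
There is a function $\eps(r)\to0$ as $r\to\infty$, depending only on $d,H,K$, such that for every admissible $U$ and all finite $0<r\le s\le T$,
\begin{equation}\label{basic}
\E|p_s-p_r|^2=2\int_r^s\E|D^2U(-\sigma,X_\sigma)|^2d\sigma\geq\frac2d\int_r^s\E\alpha_\sigma^2\,d\sigma,
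\end{equation}
\begin{equation}\label{crude}
\E\alpha_s\le Cs^{-1/2},\qquad \E|p_s-p_r|\le\eps(r).
\end{equation}
\end{lemma}
\begin{proof}
The identity in \eqref{basic} is It\^o's isometry, and the inequality is $(\Delta U)^2\le d|D^2U|^2$. Both hold also for $r=0$. Since $p$ and $q$ are martingales,
\[\E\alpha_r-\E\alpha_s=\E[H(p_s)-H(p_r)]=\E\,\B(p_s,p_r)\ge0.\]
Thus $\E\alpha_s$ is non-increasing, and \eqref{basic} gives $\frac2ds(\E\alpha_s)^2\le(\operatorname{diam}K)^2$. This is the first bound in \eqref{crude}. It follows that $\E\,\B(p_s,p_r)\le Cr^{-1/2}$. By strict convexity and compactness, for every $\theta>0$ there is $C_\theta$ with $|z-p|\le\theta+C_\theta\B(z,p)$ on $K\times K$. This gives the second bound.
\end{proof}

For $U\in\Ent_K$ let $\mu_{t,x}$ be the law of $Z$ under $\PP_{t,x}$. It is the measure associated with the translate $U(t+\cdot,x+\cdot)-U(t,x)$. Let $(\mathcal F_s)$ be the filtration of $X$, and let $\mathcal T=\bigcap_s\sigma(X_r:r\ge s)$ be the tail $\sigma$-field. For $A\in\mathcal T$ the function
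\begin{equation}\label{harm}
\phi_A(t,x)=\PP_{t,x}(A)
\end{equation}
satisfies $\phi_A(t,x)=\E_{t,x}\phi_A(-s,X_s)$ by the Markov property. It is therefore a bounded classical entire solution of $\LL_U\phi=0$.

\begin{prop}\label{prop.limit}
Let $U\in\Ent_K$. Almost surely,
\begin{equation}\label{limits}
(q_s,p_s)\to(-H(Z),Z),\qquad X_s/s\to-\nabla H(Z),\qquad \alpha_s=\E[\B(Z,p_s)\,|\,\mathcal F_s].
\end{equation}
All the measures $\mu_{t,x}$ are equivalent to $\mu_U$, and
\begin{equation}\label{repr}
(\partial_tU,\nabla U)(t,x)=\int(-H(z),z)\,\mu_{t,x}(dz).
\end{equation}
\end{prop}
\begin{proof}
The bounded martingales $p_s$ and $q_s$ converge, and so does $\alpha_s\geq0$. Its limit is zero by \eqref{crude}. This gives the first statement in \eqref{limits}. Taking conditional expectations we obtain the third statement, and applying the same argument to the translates of $U$ we obtain \eqref{repr}. The second statement follows from \eqref{SDE} and $B_s/s\to0$.

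Let $A=\{Z\in G\}$ for a Borel set $G$. If $\phi_A$ vanishes at one point, it vanishes at all earlier times by the strong maximum principle, and then at all later times by uniqueness. Hence the $\mu_{t,x}$ have the same null sets.
\end{proof}

Since $\nabla H$ is injective, \eqref{limits} expresses $Z$ as a function of the path which \emph{does not depend on} $U$. We will always regard $Z$ in this way.

\subsection{Construction of the entire solutions}
We first record a convergence lemma, in which $p_\infty$ stands for $Z$.

\begin{lemma}\label{lem.conv}
Let $U^n$ be admissible with horizons $T_n\to\infty$ (possibly $T_n=\infty$), and assume that $\nabla U^n\to\nabla U$ locally uniformly, where $U\in\Ent_K$. Then $\Law(p^n_{T_n})\to\mu_U$.
\end{lemma}
\begin{proof}
Fix $r$. The drifts are uniformly bounded and converge locally uniformly. By (F3) and Pinsker's inequality, the laws of the characteristics on $[0,r]$ converge in total variation. Hence $\Law(p_r^n)\to\Law(p_r)$. By \eqref{crude}, $\limsup_n d_1(\Law(p^n_{T_n}),\mu_U)\le2\eps(r)$. We conclude by letting $r\to\infty$.
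\end{proof}

\begin{theorem}\label{thm.exist}
The map $U\mapsto\mu_U$ is continuous from $\Ent_K$ onto $\mathcal P(K)$.
\end{theorem}
\begin{proof}
Continuity is the case $T_n=\infty$ of Lemma \ref{lem.conv}.

Let first $\mu=\sum_{i=1}^Nm_i\delta_{z_i}$ with $z_i\in K$ and $m_i>0$, and fix $T\ge1$. For $a\in\R^N$ let $U^a$ solve \eqref{HJ} for $t>-T$ with the datum
\begin{equation}\label{datum}
g^a(x)=-\log\sum_ie^{-\ell_{z_i}(-T,x)-a_i}.
\end{equation}
The weights $w_i=\partial_{a_i}g^a$ are positive and have sum one. Moreover,
\[\nabla g^a=\sum_iw_iz_i,\qquad -D^2g^a=\sum_iw_i(z_i-\nabla g^a)\otimes(z_i-\nabla g^a).\]
Thus $U^a$ is admissible with horizon $T$.

Put $F(a)=U^a(0,0)$. By comparison, $\|U^{a'}-U^a\|_\infty\le\max_i|a_i'-a_i|$. The second derivatives in $x$ are bounded uniformly in $a$, so $\nabla U^{a'}\to\nabla U^a$ uniformly as $a'\to a$. The difference $U^{a'}-U^a$ therefore solves a linear equation whose drift converges uniformly to $\nabla H(\nabla U^a)$. Its datum is $\sum_iw_i(a_i'-a_i)+O(|a'-a|^2)$, uniformly in $x$. By (F3), $F$ is differentiable and
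\[\partial_{a_i}F(a)=\E\,w_i(X_T),\]
where $X$ is the characteristic of $U^a$.

Comparison with $\ell_{z_i}+a_i$ gives $F(a)\le\min_ia_i$. The function $F(a)-m\cdot a$ is unchanged if the same constant is added to all $a_i$, and it tends to $-\infty$ as $\max_ia_i-\min_ia_i\to\infty$. Hence it has a maximum point $a$, at which $\E\,w_i(X_T)=m_i$ for all $i$. For this $a$, let $Z'$ take the value $z_i$ with conditional probability $w_i(X_T)$ given $X$. Then $Z'$ has law $\mu$, and
\[\E|Z'-p_T|^2=\E[-\Delta g^a(X_T)]=\E\alpha_T\le CT^{-1/2}.\]
Thus $d_1(\Law(p_T),\mu)\le CT^{-1/4}$, with $C$ independent of $\mu$.

For general $\mu\in\mathcal P(K)$ we take finitely supported $\mu_n\to\mu$ and carry out this construction with $T=n$. By (F2), after subtracting constants, a subsequence of the solutions converges together with its gradients to some $U\in\Ent_K$. Lemma \ref{lem.conv} gives $\mu_U=\mu$.
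\end{proof}

\section{Uniqueness of the entire solution with a prescribed measure}\label{sec.unique}
We now prove part (ii) of Theorem \ref{thm.main}. We will show that the difference of two solutions with the same measure has a limit along the characteristics. The Liouville theorem will imply that this limit depends only on $Z$, and convexity will then force the difference to vanish.

In this section $S=\supp\mu_U\subset\Reg$, and constants may also depend on $S$. There are $\delta,\kappa,C>0$ such that for all $z,p\in K$ with $\dist(z,S)\le\delta$,
\begin{equation}\label{nondeg}
\min\{\B(z,p),\B(p,z)\}\ge\kappa|z-p|^2,\qquad|\nabla H(z)-\nabla H(p)|\le C|z-p|.
\end{equation}
Indeed, choose $\delta$ such that the closed $2\delta$-neighborhood of $S$ lies in $\Reg$. Then \eqref{nondeg} follows from Taylor's formula if $|z-p|\le\delta$, and from strict convexity and compactness otherwise.

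\subsection{Decay and stability estimates}
Let $Y_s=X_s+s\nabla H(Z)$ be the deviation of the characteristic from its asymptotic ray.

\begin{lemma}\label{lem.rates}
For all $s>0$,
\begin{equation}\label{rates}
s\,\E|p_s-Z|^2+s\,\E\alpha_s+s^{-1}\E|Y_s|^2\le C.
\end{equation}
Moreover,
\begin{equation}\label{occupation}
\int_0^\infty\PP(\dist(p_s,S)>\delta)\,ds<\infty.
\end{equation}
\end{lemma}
\begin{proof}
Put $y(s)=\E|Z-p_s|^2$. We have $\B(z,p)\le(\nabla H(z)-\nabla H(p))\cdot(z-p)$. Hence \eqref{limits} and \eqref{nondeg} give $\kappa y\le\E\alpha_s\le Cy$. By \eqref{basic}, $y$ is absolutely continuous and
\[-y'\ge\tfrac2d(\E\alpha_s)^2\ge\tfrac{2\kappa^2}dy^2.\]
Thus $y(s)\le C/s$ and $\E\alpha_s\le C/s$. Next,
\[Y_s=\sqrt2B_s+\int_0^s\big(\nabla H(Z)-\nabla H(p_r)\big)dr,\]
so $\|Y_s\|_{L^2}\le\sqrt{2ds}+C\int_0^sr^{-1/2}dr\le C\sqrt s$.

If $\dist(p_s,S)>\delta$, then $\alpha_s\ge\kappa\delta^2$ by \eqref{limits} and \eqref{nondeg}. Since $\int_0^\infty\E\alpha_s^2\,ds<\infty$ by \eqref{basic}, we obtain \eqref{occupation}.
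\end{proof}

These bounds hold only at the points visited by the characteristic. The next result extends them to whole parabolic regions, and plays the role of the stability theorem of \cite{DV}. It shows that if $\Delta U$ is small at one point, then $\nabla U$ has small oscillation far upstream of that point.

\begin{theorem}\label{thm.stab}
For every $L>0$ there is $C_L$, depending only on $d$ and $L$, with the following property. Let $U\in\Ent$, $\bar p=\nabla U(t_0,x_0)$ and $\bar\alpha=-\Delta U(t_0,x_0)$. Then
\[|\nabla U(t_0-s,x)-\bar p|\le C_L\,\bar\alpha\sqrt s\qquad\text{if }s>0\text{ and }|x-x_0+s\nabla H(\bar p)|\le L\sqrt s .\]
\end{theorem}
\begin{proof}
Let $\Pi$ be the affine function of $(t,x)$ tangent to $U$ at $(t_0,x_0)$, and put $V=\Pi-U$. By Lemma \ref{lem.concave}, $V$ is convex and non-negative, and $V(t_0,x_0)=0$. Since $\partial_t\Pi=-H(\bar p)-\bar\alpha$,
\[\partial_tV+\nabla H(\bar p)\cdot\nabla V-\Delta V=\B(\nabla U,\bar p)-\bar\alpha\ge-\bar\alpha .\]
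Put $v(y)=V(t_0-s,x_0-s\nabla H(\bar p)+\sqrt s\,y)$. The maximum principle for this constant coefficient operator gives
\[(4\pi)^{-d/2}\int v(y)e^{-|y|^2/4}dy\le V(t_0,x_0)+\bar\alpha s=\bar\alpha s .\]
Hence $\int_{|y|\le L+2}v\le C_L\bar\alpha s$. A convex function is bounded at each point by its average over the unit ball around that point. Thus $0\le v\le C_L\bar\alpha s$ for $|y|\le L+1$, and by convexity again $|\nabla v|\le C_L\bar\alpha s$ for $|y|\le L$. The claim follows from $\nabla v=\sqrt s\,(\bar p-\nabla U)$.
\end{proof}

\subsection{A Liouville theorem for the linearized equation}
The following theorem says that bounded solutions of $\LL_U\phi=0$ cannot have different limits along characteristics with the same asymptotic direction.

\begin{theorem}\label{thm.liouville}
Let $U\in\Ent$ with $\supp\mu_U\subset\Reg$. Every $\mathcal T$-measurable random variable coincides $\PP$-almost surely with a Borel function of $Z$.
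\end{theorem}
\begin{proof}
It is enough to consider an event $A\in\mathcal T$. Let $\theta(z)=\PP(A\,|\,Z=z)$. We have to prove that $\theta\in\{0,1\}$ $\mu_U$-almost everywhere. Let $X,X'$ be two characteristics with law $\PP$ which have the same value of $Z$ and are conditionally independent given $Z$. The event $\{X\in A,\ X'\notin A\}$ has probability $\int\theta(1-\theta)\,d\mu_U$. Assume that this number is positive.

Let $\phi=\phi_A$ be as in \eqref{harm}. Then $\phi(-s,X_s)=\PP(A\,|\,\mathcal F_s)\to\mathbf 1_A(X)$ almost surely, and likewise for $X'$. By \eqref{rates} and Fatou's lemma, almost surely the quantity
\begin{equation}\label{good}
T\alpha_T+T|p_T-Z|^2+T^{-1}\big(|Y_T|^2+|Y_{2T}|^2+|Y'_{2T}|^2\big)
\end{equation}
is bounded along some sequence $T\to\infty$. We can therefore fix two paths, a common value $Z\in S$ and a sequence $T\to\infty$ along which \eqref{good} is bounded and
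\begin{equation}\label{twolimits}
\phi(-2T,X_{2T})\to1,\qquad\phi(-2T,X'_{2T})\to0.
\end{equation}

We blow up around the common ray. With $v=\nabla H(Z)$, put
\[\phi_T(\tau,y)=\phi(t,x),\qquad t=T\tau,\quad x=T\tau v+\sqrt T\,y .\]
Then $0\le\phi_T\le1$ and
\[\partial_\tau\phi_T+b_T\cdot\nabla\phi_T=\Delta\phi_T,\qquad b_T(\tau,y)=\sqrt T\,\big(\nabla H(\nabla U(t,x))-v\big).\]

We claim that $b_T$ is bounded on each compact subset of $\{\tau<-1\}$, uniformly in $T$. We apply Theorem \ref{thm.stab} at $(t_0,x_0)=(-T,X_T)$ with $s=T(-\tau-1)$, which is comparable to $T$ on such a set. By \eqref{good} and \eqref{nondeg},
\[x-X_T+s\nabla H(p_T)=\sqrt T\,y-Y_T+s\big(\nabla H(p_T)-v\big)=O(\sqrt T).\]
Hence $|\nabla U(t,x)-p_T|\le C\alpha_T\sqrt T=O(T^{-1/2})$. It follows that $|\nabla U(t,x)-Z|=O(T^{-1/2})$, and the claim is a consequence of \eqref{nondeg}.

By the interior $L^q$ estimates, along a subsequence $\phi_T$ and $\nabla\phi_T$ converge locally uniformly in $\{\tau<-1\}$, and $b_T$ converges locally in the weak-$*$ sense. The limit $\bar\phi$ is a strong solution of a linear parabolic equation with locally bounded drift, and $0\le\bar\phi\le1$. We may also assume that $Y_{2T}/\sqrt T\to y_1$ and $Y'_{2T}/\sqrt T\to y_0$. Then \eqref{twolimits} gives
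\[\bar\phi(-2,y_1)=1,\qquad\bar\phi(-2,y_0)=0.\]
By the strong maximum principle, the first equality implies $\bar\phi\equiv1$ for $\tau<-2$, and the second one implies $\bar\phi\equiv0$ in the same region. This is a contradiction.
\end{proof}

\subsection{The measure determines the solution}
Let $U^1,U^2\in\Ent_K$ have the same measure $\mu$, with $S=\supp\mu\subset\Reg$. Put $W=U^1-U^2$ and $b^i=\nabla H(\nabla U^i)$, and let $\PP^i$ be the law of the characteristic of $U^i$ from $(0,0)$. All functions under the time integrals below are evaluated at $(-s,X_s)$. We define the non-decreasing functions
\[e_1(T)=\E^1\int_0^T\B(\nabla U^2,\nabla U^1)\,ds,\qquad e_2(T)=\E^2\int_0^T\B(\nabla U^1,\nabla U^2)\,ds .\]
By \eqref{diff}, \eqref{ito} and $W(0,0)=0$, we have $\E^1W(-T,X_T)=-e_1(T)$ and $\E^2W(-T,X_T)=e_2(T)$. Hence
\begin{equation}\label{sym}
e_1(T)+e_2(T)=\E^2W(-T,X_T)-\E^1W(-T,X_T).
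\end{equation}

\begin{lemma}\label{lem.energy}
The functions $e_1,e_2$ are bounded, and for $i=1,2$
\begin{equation}\label{energy}
\E^i\int_0^\infty\big(|\nabla W|^2+|b^1-b^2|^2\big)ds<\infty.
\end{equation}
\end{lemma}
\begin{proof}
Since $Z$ has the same law under $\PP^1$ and $\PP^2$, we can couple characteristics $X^1,X^2$ with these laws so that they have the same value of $Z$. Then $X_T^2-X_T^1=Y^2_T-Y^1_T$. Put $p^i_T=\nabla U^i(-T,X_T^i)$. By concavity, with all functions evaluated at time $-T$,
\begin{align*}
W(X^2_T)-W(X^1_T)&=\big[U^1(X^2_T)-U^1(X^1_T)\big]+\big[U^2(X^1_T)-U^2(X^2_T)\big]\\
&\le(p_T^1-p^2_T)\cdot(Y^2_T-Y^1_T).
\end{align*}
By \eqref{rates}, the first factor is $O(T^{-1/2})$ in $L^2$ and the second one is $O(T^{1/2})$ in $L^2$. Hence \eqref{sym} gives $e_1+e_2\le C$.

At times when $\dist(\nabla U^i(-s,X_s),S)\le\delta$, the integrand in \eqref{energy} is at most a constant times the integrand of $e_i$, by \eqref{nondeg}. At the other times it is bounded, and the set of those times has finite expected measure by \eqref{occupation}.
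\end{proof}

\begin{theorem}\label{thm.unique}
Under the above assumptions, $U^1=U^2$.
\end{theorem}
\begin{proof}
Under either $\PP^i$, formula \eqref{ito} and Lemma \ref{lem.energy} show that $W(-s,X_s)$ is the sum of an $L^2$-bounded martingale and a monotone process with integrable limit. It therefore converges almost surely and in $L^1(\PP^i)$ to
\[W_\infty:=\limsup_{n\to\infty}W(-n,X_n),\]
which is a $\mathcal T$-measurable function of the path. By Theorem \ref{thm.liouville}, there is a Borel function $w$ such that $W_\infty=w(Z)$ $\PP^1$-almost surely.

By (F3) and \eqref{energy}, the relative entropy of $\PP^2$ with respect to $\PP^1$ on $[0,T]$ is bounded uniformly in $T$. The densities are thus uniformly integrable, and $\PP^2\ll\PP^1$ on the whole path space. Hence $W_\infty=w(Z)$ holds also $\PP^2$-almost surely. Letting $T\to\infty$ in \eqref{sym}, we obtain
\[e_1(\infty)+e_2(\infty)=\int w\,d\mu-\int w\,d\mu=0 .\]

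Since $X_s$ has a positive density and $\B$ vanishes only on the diagonal, $\nabla W=0$ for $t\le0$. The equation then gives $\partial_tW=0$, so $W=0$ for $t\le0$. By (F1), $W=0$ also for $t>0$.
\end{proof}

Theorems \ref{thm.exist} and \ref{thm.unique} give parts (i) and (ii) of Theorem \ref{thm.main}. The last assertion of that theorem follows because a continuous bijection between compact metric spaces is a homeomorphism.

\section{Description of the long time asymptotics}\label{sec.asympt}
In this last section we relate the behavior of $U\in\Ent$ to the set $S=\supp\mu_U$. We call $U$ a \emph{traveling wave} with parameters $(c,\lambda)\in\R^d\times\R$ if $U(t,x)=V(x-ct)-\lambda t$. For $c\in\R^d$ let $\lambda^-_c$ and $\lambda^+_c$ be the minimum and the maximum of $H(z)-c\cdot z$ on $S$, and let $S^\pm_c\subset S$ be the sets where they are attained.

\begin{prop}\label{prop.shape}
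Let $U\in\Ent$.
\begin{enumerate}
\item[(i)] $U\geq\min_{z\in S}\ell_z$, and $R^{-1}U(Rt,Rx)\to\min_{z\in S}\ell_z(t,x)$ as $R\to\infty$.
\item[(ii)] $U$ is a traveling wave with parameters $(c,\lambda)$ if and only if $H(z)-c\cdot z=\lambda$ on $S$.
\item[(iii)] For every $c$, each limit of $U(t_n+\cdot,ct_n+\cdot)-U(t_n,ct_n)$ with $t_n\to\pm\infty$ is a traveling wave with parameters $(c,\lambda^\pm_c)$, whose measure is supported in $S^\pm_c$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) All $\mu_{t,x}$ have support $S$. Integrating \eqref{repr} along the segment from $(0,0)$ to $(t,x)$ gives the lower bound. By concavity, $U$ lies below its tangent plane at $(-s,X_s)$, so $\limsup_RR^{-1}U(Rt,Rx)\le q_st+p_s\cdot x$. As $s\to\infty$, the right-hand side converges almost surely to $\ell_Z(t,x)$. This gives the upper bound.

(ii) The function $U$ is such a wave exactly when $\partial_tU+c\cdot\nabla U\equiv-\lambda$. One implication follows from \eqref{repr} and the other one from \eqref{limits}.

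(iii) For fixed $x$, the function $t\mapsto U(t,x+ct)$ is concave. By (i), its quotient by $t$ tends to $-\lambda_c^\pm$ as $t\to\pm\infty$, and hence so does its derivative. Every limit is thus a traveling wave with the stated parameters. Its measure is a limit of the $\mu_{t_n,ct_n}$ by Theorem \ref{thm.exist}, so it is supported in $S$. We conclude by (ii).
\end{proof}

For the model Hamiltonian $|p|^m$ we obtain a classification without any growth assumption. For $m=2$ it reduces, through $\psi=e^{-V}$, to the classical representation of the positive solutions of $\Delta\psi=\lambda\psi$.

\begin{corollary}
Let $m>1$ and $\lambda>0$. The solutions $V\in C^2(\R^d)$ of $-\Delta V+|\nabla V|^m=\lambda$, modulo constants, are in one-to-one correspondence with the probability measures on the sphere $\{|z|=\lambda^{1/m}\}$.
\end{corollary}
\begin{proof}
By the interior gradient estimate of \cite{Lions} and \cite[Appendix]{LL89}, any solution in a ball of radius one satisfies $|\nabla V|\le C(d,m,\lambda)$ at the center. Thus $V(x)-V(0)-\lambda t$ belongs to $\Ent$. For $H(p)=|p|^m$ the set $\Reg$ contains $\R^d\setminus\{0\}$. The claim follows from Theorem \ref{thm.main} and Proposition \ref{prop.shape}(ii).
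\end{proof}

For finitely many atoms the asymptotic waves have definite positions.

\begin{corollary}\label{cor.merger}
Let $U\in\Ent$ and $S=\{z_1,\dots,z_N\}\subset\Reg$. Then $U-\min_i\ell_{z_i}$ is bounded. For every $c$, the function $U(t,x+ct)+\lambda_c^\pm t$ converges as $t\to\pm\infty$ to a traveling wave profile which stays at bounded distance from $\min_{z\in S_c^\pm}z\cdot x$.
\end{corollary}
\begin{proof}
Consider the functions $U^a$ in the proof of Theorem \ref{thm.exist} for $\mu=\mu_U$. Let $\beta=\min\{1,\kappa\}$, with $\kappa$ as in \eqref{nondeg}, and
\[\underline U=-\beta^{-1}\log\sum_ie^{-\beta(\ell_{z_i}+a_i)}.\]
With $w_i=\partial_{a_i}\underline U$ and $\bar z=\nabla\underline U=\sum_iw_iz_i$, we compute
\[\partial_t\underline U+H(\nabla\underline U)-\Delta\underline U=\sum_iw_i\big(\beta|z_i-\bar z|^2-\B(z_i,\bar z)\big)\le0 .\]
Since $\beta\le1$, we also have $\underline U(-T,\cdot)\le g^a$. By comparison,
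\[\min_i(\ell_{z_i}+a_i)-\beta^{-1}\log N\le U^a\le\min_i(\ell_{z_i}+a_i).\]
Normalize the maximizer $a$ by $\min_ia_i=0$. Then
\[-m\cdot a\ge F(a)-m\cdot a\ge F(0)\ge-\beta^{-1}\log N,\]
so $a$ is bounded uniformly in $T$. The entire solution obtained as $T\to\infty$ is therefore at bounded distance from $\min_i\ell_{z_i}$, and it equals $U$ by Theorem \ref{thm.unique}.

As $t\to\pm\infty$, the function $\min_i\ell_{z_i}(t,x+ct)+\lambda^\pm_ct$ converges to $\min_{z\in S^\pm_c}z\cdot x$. Hence $U(t,x+ct)+\lambda_c^\pm t$ is concave in $t$ and remains bounded in this limit, so it converges. The limit is a traveling wave profile by Proposition \ref{prop.shape}(iii).
\end{proof}

Let in particular $d=1$, $H''>0$ and $z_1>\dots>z_N$. Dirac masses correspond to constant solutions of \eqref{CL}, and measures with two atoms to viscous shocks. For $N\geq3$, the solution $u=\partial_xU$ consists, as $t\to-\infty$, of $N-1$ viscous shocks joining $z_i$ to $z_{i+1}$ and moving with their Rankine--Hugoniot speeds. As $t\to+\infty$ they have merged into one shock joining $z_1$ to $z_N$. The states of such a merger determine $S$, by Proposition \ref{prop.shape}(i) and the strict convexity of $H$. Hence the mergers with given states form exactly one $(N-1)$-parameter family, indexed by the weights of the atoms.

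\begin{proof}[Proof of Theorem \ref{thm.omega}]
The inclusion $\omega(U_0)\subset\Ent_K$ follows from (F1) and (F2). Call $V\in\Ent_K$ \emph{good} if $\mu_V$ is supported in the interior of $K$ and gives no mass to $\{\nabla H=0\}$, which contains at most one point. By Theorem \ref{thm.main}, there is a countable dense set of good solutions. For good $V$ and $n\in\mathbb N$, let $O_{V,n}$ be the set of $U_0\in\mathcal X_K$ such that for some $T>n$
\[\sup_{|t|,|x|\le n}|U(T+t,x)-U(T,0)-V(t,x)|<1/n .\]
This set is open by (F1). Since $\omega(U_0)$ is closed, Baire's theorem reduces the claim to the density of each $O_{V,n}$.

Fix $U_0\in\mathcal X_K$ and $\rho>0$. By \eqref{repr}, there is $\sigma>0$ such that the closed ball of radius $\sigma$ around each value of $\nabla V$ lies in $K$. Put
\[M=\big(2\max_K|z|+\sigma\big)\rho,\qquad\Gamma(x)=(M-\sigma|x|)_+,\qquad G(x)=V(-T,x)-V(-T,0),\]
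and
\[\tilde U_0=\max\{G-\Gamma,\ \min\{U_0,\ G+\Gamma\}\}.\]
Then $\tilde U_0\in\mathcal X_K$, $\tilde U_0=U_0$ for $|x|\le\rho$, and $|\tilde U_0-G|\le\Gamma$.

Let $\tilde U$ be the solution with datum $\tilde U_0$, and put $W(t,x)=\tilde U(T+t,x)-V(t,x)+V(-T,0)$ for $t\geq-T$. Choose $\Lambda$ such that $\B(z,p)\le\Lambda|z-p|^2$ on $K\times K$. By \eqref{diff}, $-\Lambda|\nabla W|^2\le\LL_VW\le0$. Thus both $W$ and $e^{-\Lambda W}-1$ are bounded subsolutions for $\LL_V$. At $t=-T$ they vanish for $|x|\ge M/\sigma$. Using \eqref{ito} for the characteristics of $V$, we get
\[|W(t,x)|\le C(M,\Lambda)\,\PP_{t,x}\big(|X_T|\le M/\sigma\big).\]
By Proposition \ref{prop.limit}, $X_T/T\to-\nabla H(Z)\ne0$ almost surely under $\PP_{t,x}$. Hence $W\to0$ pointwise as $T\to\infty$, and locally uniformly by (F2). Therefore $\tilde U_0\in O_{V,n}$ for large $T$. Since $\rho$ is arbitrary, $O_{V,n}$ is dense.
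\end{proof}

Theorem \ref{thm.main} is a complete classification when $D^2H>0$. For degenerate $H$, existence holds for every measure, but we have proved uniqueness only under the condition $\supp\mu\subset\Reg$. We have also assumed throughout that the gradient is bounded. This leaves two questions.

\begin{problem}
Decide whether $\mu_U$ determines $U$ when its support meets the complement of $\Reg$, for instance when $H(p)=|p|^m$ with $m\neq2$ and $0\in\supp\mu_U$.
\end{problem}

\begin{problem}
Extend the classification to entire solutions with unbounded gradient, and determine which measures with unbounded support occur.
\end{problem}

\end{document}
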